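\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Roman{mainthm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oo}{\mathfrak o}
\newcommand{\g}{\mathfrak g}
\newcommand{\nn}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\M}{\mathrm M}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
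\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Representation growth of special linear groups]{The degree of representation growth\\ of special linear groups tends to $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha(G)$ be the abscissa of convergence of the representation zeta function of a group $G$. We prove that $\alpha(\SL_n(\oo))$ tends to $1/4$ as $n\to\infty$, uniformly over the valuation rings $\oo$ of all $p$-adic fields. We also prove that $\alpha(\SL_n(\Z))$ tends to $1/4$. As a consequence, the same limit holds for all arithmetic groups of type $\mathsf A_{n-1}$ in characteristic zero with the congruence subgroup property. The proof reduces the count of characters to a volume estimate for large complex matrices, which is obtained from Fourier analysis and the Ohsawa--Takegoshi extension theorem.
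\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with valuation ring $\oo$, uniformizer $\pi$ and residue cardinality $q$. The irreducible characters of $\SL_n(\oo)$ have not been classified, but one may still ask how quickly their number grows with the degree. In this article we answer this question asymptotically in $n$, both for $\SL_n(\oo)$ and for $\SL_n(\Z)$.

\subsection{The basic definitions}
The \textbf{representation zeta function} of a group $G$ is
\[
\zeta_G(s)=\sum_\chi\chi(1)^{-s}.
\]
The sum runs over the finite-dimensional irreducible complex characters of $G$, which are required to be continuous if $G$ is profinite. We write $\alpha(G)$ for the abscissa of convergence of $\zeta_G$. If $R_X(G)$ is the number of such characters of degree at most $X$, then, for the groups considered here,
\[
\alpha(G)=\limsup_{X\to\infty}\frac{\log R_X(G)}{\log X}.
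\]
This number is the \textbf{degree of representation growth} of $G$. It is unchanged on passing to a subgroup of finite index \cite[Corollary~4.5]{LL}.

\subsection{Regular characters and compact $p$-adic groups}
The regular characters form the largest explicitly enumerated family. Their contribution to the zeta function was computed by Krakovski, Onn and Singla \cite{KOS} in type $\mathsf A$, and by Shechter \cite{Shechter} for symplectic and orthogonal groups. Its abscissa is $2/h$, where $h$ is the Coxeter number. For $\SL_2(\oo)$ and $\SL_3(\oo)$ this is the abscissa of the full zeta function \cite{Jaikin,AKOV13}.

In large rank the regular characters are far from dominant. Larsen and Lubotzky \cite[Theorem~8.1]{LL} proved that $\alpha\ge1/15$ for compact open subgroups of isotropic simple groups, and left open the problem of finding the true rate of growth. Aizenbud and Avni \cite{AA16} obtained the first upper bound independent of the rank, namely $\alpha(\SL_n(\oo))\le22$, and Budur \cite{Budur} lowered it to $2$. These upper bounds come from Frobenius' formula for surface groups, which evaluates $\zeta_G$ at even integers. Our first result determines the limit.

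\begin{mainthm}\label{thm:local}
There is a sequence $\eps_n\to0$ such that, for every $n\ge2$, every prime $p$ and every finite extension $F$ of $\Q_p$,
\[
\frac14\le\frac{\lfloor n^2/4\rfloor}{n^2-1}\le\alpha(\SL_n(\oo))\le\frac14+\eps_n .
\]
The upper bound also holds for all compact open subgroups of $\mathbf G(F)$, where $\mathbf G$ is any absolutely almost simple $F$-group of type $\mathsf A_{n-1}$.
\end{mainthm}

\subsection{Arithmetic groups}
Avni, Klopsch, Onn and Voll \cite[Theorem~1.1]{AKOV16} attached a constant $\alpha_\Phi$ to each irreducible root system $\Phi$. It equals $\alpha(\Gamma)$ for every arithmetic group $\Gamma$ over a number field that arises from a simply connected group of absolute type $\Phi$ and has finite congruence kernel. They posed the problem of determining these constants. One has $\alpha_{\mathsf A_1}=2$ and $\alpha_{\mathsf A_2}=1$ \cite{LL,AKOV13}. To our knowledge, the best published bounds valid in all ranks are $1/15\le\alpha_{\mathsf A_\ell}\le2$ \cite{LL,AA18,Budur}.

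\begin{mainthm}\label{thm:global}
We have $\lim_{n\to\infty}\alpha(\SL_n(\Z))=1/4$. Equivalently, $\lim_{\ell\to\infty}\alpha_{\mathsf A_\ell}=1/4$.
\end{mainthm}

\subsection{A complex integral}
For a complex $n\times n$ matrix $x$ put $H(x)=\det\bigl(1+(\ad x)^*\ad x\bigr)$. This is the archimedean counterpart of the size of an adjoint orbit. Define
\begin{equation}\label{eq:sigma}
\sigma_n=\inf\Bigl\{\sigma:\int_{\sll_n(\C)}H(x)^{-\sigma}\,dx<\infty\Bigr\}.
\end{equation}
Both upper bounds above are deduced from the following theorem.

\begin{mainthm}\label{thm:complex}
We have $\lim_{n\to\infty}\sigma_n=9/8$.
\end{mainthm}

The exponent $\sigma_n$ describes $H$ at arbitrarily large scales, with $n$ fixed. A theorem of Berndtsson shows that the volume of $\{\log H<T\}$ is log-concave in $T$. We may therefore fix the scale and let $n$ grow instead. At a fixed scale, $H(x)$ is determined up to a small error by finitely many traces of words in $x$ and $x^*$. This observation, in the spirit of Voiculescu's microstates \cite{Voiculescu}, lets us replace $\ad x$ by the map $y\mapsto xy-yx'$, with $x'$ independent of $x$. The volume is then controlled by the norm of an integral operator. After a Fourier transform this operator preserves conjugacy classes, and we bound it on each class by degenerating its kernel to one that can be integrated explicitly.

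We do not determine $\alpha(\SL_n(\oo))$ for an individual $n$, and the argument gives no useful rate for $\eps_n$. It also does not give the limit in types $\mathsf B$, $\mathsf C$ and $\mathsf D$.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states the analytic results that we quote. In Section~\ref{sec:reduction} we compare the abscissae with $\sigma_n$ and prove the lower bound. Section~\ref{sec:bounded} contains the main estimate, for matrices of bounded norm. Section~\ref{sec:end} removes the bound on the norm and completes the proofs.

\section{Notation and preliminaries}\label{sec:prelim}

Outside Section~\ref{sec:reduction}, the letter $C$ and the symbol $O(\cdot)$ denote absolute constants, which may change from line to line.

\subsection{Matrices and minors}
Put $\g=\M_n(\C)$. Its subspaces of diagonal, upper triangular, strictly upper triangular and strictly lower triangular matrices are $\mathfrak t$, $\bb$, $\nn$ and $\nn_-$. Put $\sG=\GL_n(\C)$ and $\sK=\mathrm U(n)$. Let $\sT$ and $\sU$ be the diagonal and upper unitriangular subgroups of $\sG$. For $\tau\in\mathfrak t$ let $\Delta(\tau)=\prod_{i<j}(\tau_i-\tau_j)$.

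For an operator $A$ on a Hermitian space, $\|A\|$ and $\|A\|_2$ are the operator and Hilbert--Schmidt norms, and $s_1(A)\ge s_2(A)\ge\cdots$ are the singular values. Set
\[
D(A)=\det(1+A^*A)=\sum_{j\ge0}\|{\wedge^j}A\|_2^2 .
\]
Thus $D(A)$ is the sum of the squared moduli of all minors of $A$, including the empty minor $1$. Let $H(x,x')$ be the value of $D$ at the operator $y\mapsto xy-yx'$ on $\g$, so that $H(x)=H(x,x)$.

\begin{lem}\label{lem:triangular}
If $x$ has eigenvalues $\gamma_1,\dots,\gamma_n$, then $H(x)\ge\prod_iD(x-\gamma_i)\ge|\Delta(\gamma)|^4$.
\end{lem}
\begin{proof}
A product of minors of the diagonal blocks of a block triangular matrix $A$ is a minor of $A$. Hence $D(A)$ is at least the product of the values of $D$ on those blocks. After a unitary conjugation, $x$ is triangular. Then $\ad x$ is block triangular for the decomposition of $\g$ into columns, with diagonal blocks $x-\gamma_i$. This gives the first inequality. The same observation applied to $x-\gamma_i$ gives the second.
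\end{proof}

\subsection{Measures}
Each complex matrix coordinate carries $n/\pi$ times Lebesgue measure (here $\pi=3.14\ldots$), and $\sK$ carries its Haar probability measure. The Gaussian $\Phi(x)=e^{-n\|x\|_2^2}$ then has integral $1$. The Fourier transform
\[
\hat f(Y)=\int_\g f(x)\,e^{2in\operatorname{Re}\tr(xY)}\,dx
\]
is unitary and fixes $\Phi$. Comparison with a Gaussian shows that
\begin{equation}\label{eq:balls}
\vol\{b\in\bb:\|b\|_2^2\le ne^{2S}\}\le e^{(2S+1)n^2}\quad(S\ge0),\qquad
\vol\{x\in\g:\|x\|<1\}\ge e^{-Cn^2}.
\end{equation}
For the second inequality, recall that the expected norm of a matrix with density $\Phi$ is bounded independently of $n$ \cite[\S4.4]{Vershynin}.

We use three classical integration formulae. The first comes from the Schur decomposition:
\begin{equation}\label{eq:schur}
\int_\g f=c_n\int_{\mathfrak t}\int_\sK\int_\nn f\bigl(k(\tau+\nu)k^{-1}\bigr)\,|\Delta(\tau)|^2\,d\nu\,dk\,d\tau,\qquad c_n=\prod_{j=1}^n\frac{n^{j-1}}{j!}.
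\end{equation}
Next, let $dg$ be the Haar measure on $\sG$ with density $|\det g|^{-2n}$. Write $g=kua$ with $k\in\sK$, $u\in\sU$ and $a$ positive diagonal. Then
\begin{equation}\label{eq:iwasawa}
dg=c_n'\,dk\,du\prod_i\frac{da_i}{a_i},\qquad c_n'=\prod_{j=1}^n\frac{2n^j}{(j-1)!}.
\end{equation}
Both constants are found by integrating $\Phi$. Both are at most $e^{Cn^2}$, since $n^j/j!\le e^n$.

Finally, for $u\in\sU$ and $0\le j\le n$ put
\[
\delta_j(u)=\log\|ue_{j+1}\wedge\dots\wedge ue_n\|,\qquad w(u)=\exp\Bigl(-2\sum_j\delta_j(u)\Bigr).
\]
Note that $\delta_0=\delta_n=0$. The Gindikin--Karpelevich formula \cite[Ch.~IV, \S6]{Helgason} gives, for $0<\eps\le1$,
\begin{equation}\label{eq:GK}
\int_\sU w(u)^{1+\eps}\,du=\prod_{i<j}\frac{n}{\eps(j-i)}\le(e/\eps)^{n^2}.
\end{equation}
Identify $\sU$ with the big cell of the flag variety, by sending $u$ to the flag with terms $\langle ue_{j+1},\dots,ue_n\rangle$. The $\sK$-invariant measure on flags is then proportional to $w(u)^2\,du$.

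\subsection{Two theorems from complex analysis}
Let $\mathcal D\subseteq\C^M\times\C$ be a pseudoconvex domain. Write $\mathcal D_t$ for its fibre over $t\in\C$.

\begin{theo}[Ohsawa--Takegoshi \cite{OT}]\label{thm:OT}
Suppose that $\mathcal D$ is bounded and contained in $\{|t|<1\}$, and let $\psi$ be plurisubharmonic on $\mathcal D$. Every holomorphic function $E_0\in L^2(\mathcal D_0,e^{-\psi})$ has a holomorphic extension $E$ to $\mathcal D$ with
\[
\int_{\mathcal D}|E|^2e^{-\psi}\le C\int_{\mathcal D_0}|E_0|^2e^{-\psi}.
\]
The constant $C$ does not depend on $M$, $\mathcal D$ or $\psi$.
\end{theo}

\begin{theo}[{Berndtsson \cite[Theorem~1.1]{Berndtsson}}]\label{thm:B}
If $\mathbf K_t$ is the Bergman kernel of $\mathcal D_t$, then $\log\mathbf K_t(z,z)$ is plurisubharmonic on $\mathcal D$, or identically $-\infty$.
\end{theo}

A domain is \textbf{balanced} if it is stable under multiplication by scalars of modulus at most $1$. If $\mathcal D_t$ is bounded and balanced, then $\mathbf K_t(0,0)=1/\vol(\mathcal D_t)$, by the mean value property.

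\section{Characters and adjoint orbits}\label{sec:reduction}

In this section $n$ is fixed, and constants may depend on $n$ and on the exponents $s$ and $\sigma$. We prove the following theorem.

\begin{theo}\label{thm:reduction}
Let $n\ge2$.
\begin{enumerate}
\item If $U$ is a compact open subgroup of $\mathbf G(F)$, with $\mathbf G$ absolutely almost simple of type $\mathsf A_{n-1}$, then $\alpha(U)\le2(\sigma_n-1)$.
\item We have $\alpha(\SL_n(\oo))\ge\lfloor n^2/4\rfloor/(n^2-1)$.
\item If $n\ge3$, then $\alpha(\SL_n(\Z))\le2(\sigma_n-1)+2/(n-1)$.
\end{enumerate}
\end{theo}

\subsection{Comparison of local fields}
Let $\mathfrak h$ be an $F$-form of $\sll_n$, with a chosen basis. For $x\in\mathfrak h$ let $H_F(x)$ be the largest normalized absolute value of a minor of $\ad x$, again including the empty minor. A change of basis alters $H_F$ by a bounded factor. For $\sll_n(\Q_p)$ we use a basis of $\sll_n(\Z)$ and give $\sll_n(\Z_p)$ measure $1$.

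\begin{lem}\label{lem:fields}
If $\sigma>\sigma_n$, then $\int_{\mathfrak h}H_F^{-\sigma}<\infty$. For $\mathfrak h=\sll_n(\Q_p)$ the integral is bounded independently of $p$.
\end{lem}
\begin{proof}
This is the usual computation on a resolution; compare \cite{Denef,CLT}. Choose a smooth projective compactification $Y$ of $\mathfrak h$ over $F$, with strict normal crossings boundary $\bigcup E_i$, on which the minors of $\ad x$ define a morphism to projective space. Let $\lambda_i$ be the largest pole order of a minor along $E_i$, and let $\kappa_i$ be the pole order of $dx$. The entries of $\ad x$ span the linear forms on $\mathfrak h$, so $\lambda_i\ge1$.

In local coordinates $t_i$ adapted to the boundary, $H_F^{-\sigma}\,dx$ is comparable with $\prod_i|t_i|^{\sigma\lambda_i-\kappa_i}\,dt$. After an embedding of $F$ in $\C$, the same holds for the integrand of \eqref{eq:sigma}, with $|\cdot|^2$ in place of $|\cdot|$. Hence $\sigma_n=\max_i(\kappa_i-1)/\lambda_i$, and the first assertion follows.

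For the second, take $Y$ over $\Q$ and put $d=n^2-1$. At almost all primes these data have good reduction, and the monomial description is exact on each residue disc. There are $O(p^{d-j})$ residue discs that meet exactly $j$ boundary components, and each contributes $O(p^{j-d})$.
\end{proof}

\subsection{The orbit method}
For a sufficiently small $\oo$-Lie lattice $\mathfrak k\subseteq\mathfrak h$, the irreducible characters of $\exp\mathfrak k$ correspond to the coadjoint orbits in the Pontryagin dual $\widehat{\mathfrak k}$. The degree of a character is the square root of the size of its orbit. The orbit of $\xi$ has size equal to the index of the radical of the form $\xi([\cdot,\cdot])$; see \cite{Howe,Jaikin}.

The Killing form identifies $\widehat{\mathfrak k}$ with $\mathfrak h/\mathfrak k^\perp$. By the theory of elementary divisors, the orbit of the class of $x$ has size comparable with $H_F(x)$. Therefore
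\begin{equation}\label{eq:orbit}
\zeta_{\exp\mathfrak k}(s)<\infty\quad\Longleftrightarrow\quad\int_{\mathfrak h}H_F(x)^{-1-s/2}\,dx<\infty .
\end{equation}
Together with Lemma~\ref{lem:fields}, this proves Theorem~\ref{thm:reduction}(1).

\begin{proof}[Proof of Theorem~\ref{thm:reduction}(2)]
As in \cite[\S8]{LL}, we use elements that are adapted to a distant vertex of the building. Put $k=\lfloor n/2\rfloor$, $l=n-k$ and $d=n^2-1$, and write matrices in blocks of sizes $k,l$. For $b\ge1$ let $X_b$ be the set of traceless matrices
\[
x\in\begin{pmatrix}\pi^{-2b}\oo&\pi^{-3b}\oo\\ \pi^{-b}\oo&\pi^{-2b}\oo\end{pmatrix}
\]
for which $\pi^{3b}x_{12}$ has rank $k$ modulo $\pi$. Its measure is $\gg q^{2bd}$.

For $x\in X_b$, the alternating form $\tr(x[y,z])\bmod\oo$ on $\M_n(\oo)$ vanishes on the lattice
\[
\oo\cdot1+\begin{pmatrix}\pi^{b}\oo&\oo\\ \pi^{2b}\oo&\pi^{b}\oo\end{pmatrix},
\]
which has index $q^{bd}$. So the radical of the form has index at most $q^{2bd}$, and $H_F(x)\ll q^{2bd}$.

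The image of $\pi^{3b}x$ modulo $\pi^b$ is the span of the first $k$ basis vectors of $(\oo/\pi^b)^n$. This summand has at least $q^{bkl}$ translates under $\GL_n(\oo)$. Hence $X_b$ has at least $q^{bkl}$ disjoint $\GL_n(\oo)$-conjugates. Their contribution to the integral in \eqref{eq:orbit} is $\gg q^{b(kl-sd)}$. The sets obtained for different $b$ are disjoint, so the integral diverges at $s=kl/d$.
\end{proof}

\subsection{Large primes}
For the Euler product we need a bound that is uniform in $p$, so we cannot pass to a congruence subgroup. We use instead a descent through inertia groups, similar to those in \cite{Jaikin,AKOV16}.

Let $p$ be large in terms of $n$, and put $\cR=\M_n(\Z/p^r)$. Consider a unital subring $\cS$ with $p\cR\subseteq\cS\subseteq\cR$, and let $J$ be its radical. Then $p\cR\subseteq J$ and $J^n\subseteq p\cR$. The preimage $P$ of $1+J$ in $\GL_n(\Z_p)$ is thus a torsion-free pro-$p$ group with $\gamma_{3n}(P)\subseteq P^{p^2}$. The orbit method of \cite{Gonzalez} applies to it. It shows that the irreducible characters of $1+J$ are the functions
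\begin{equation}\label{eq:kirillov}
\chi_\omega(\exp y)=|\omega|^{-1/2}\sum_{f\in\omega}f(y),
\end{equation}
where $\omega$ runs over the $(1+J)$-orbits in $\widehat J$.

For $\xi\in\widehat\cS$ let $\cS_\xi$ be the radical of the alternating form $B_\xi(y,z)=\xi([y,z])$. Fix $s>0$. For an $\cS^\times$-stable subset $\Omega\subseteq\widehat J$, put
\[
Z(\cS,\Omega)=\sum_\chi\chi(1)^{-s},\qquad
Z^*(\cS,\Omega)=\sum_{\xi|_J\in\Omega}[\cS:\cS_\xi]^{-1-s/2}.
\]
The first sum is over the irreducible characters of $\cS^\times$ that lie over some $\chi_\omega$ with $\omega\subseteq\Omega$.

\begin{lem}\label{lem:descent}
We have $Z(\cS,\Omega)\le c\,Z^*(\cS,\Omega)$, where $c$ depends only on $n$ and $s$.
\end{lem}
\begin{proof}
We use induction on $\dim\cS/p\cR\le n^2$. We may assume that $\Omega$ is a single $\cS^\times$-orbit. Choose $f\in\Omega$, and let $\omega$ be its $(1+J)$-orbit. The set $\cS_f=\{y\in\cS:f([y,J])=1\}$ is a subring, and its unit group is the stabilizer of $f$. So the inertia group of $\chi_\omega$ is $\cT^\times$, where $\cT=\cS_f+J$.

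Suppose first that $\cT\ne\cS$. Let $\Omega'$ be the set of characters of the radical of $\cT$ whose restriction to $J$ lies in $\omega$. By Clifford theory and \eqref{eq:kirillov},
\[
Z(\cS,\Omega)=[\cS^\times:\cT^\times]^{-s}Z(\cT,\Omega').
\]
If $\xi|_J\in\omega$, then $\cT=J+J^\perp$ with respect to $B_\xi$. Hence $\cT^\perp\subseteq\cT$, and $[\cS:\cS_\xi]=[\cS:\cT]^2[\cT:\cT_{\xi|\cT}]$. Counting conjugates of $\omega$ and extensions from $\cT$ to $\cS$ gives
\[
Z^*(\cS,\Omega)=[\cS^\times:\cT^\times]\,[\cS:\cT]^{-1-s}Z^*(\cT,\Omega').
\]
In each of these rings the proportion of units is at least $2^{-n}$. So the two indices are comparable, and the induction hypothesis applies.

Suppose now that $\cT=\cS$, so that $\Omega=\omega$. Put $\bar\cS=\cS/J$ and $L=\bar\cS^\times$, a product of finite general linear groups. The obstruction to extending $\chi_\omega$ to $\cS^\times$ is a class of $p$-power order in $H^2(L,\C^\times)$ \cite[Ch.~11]{Isaacs}. The corresponding product of special linear groups has index prime to $p$ in $L$, and has trivial Schur multiplier for $p\ge5$ \cite{Steinberg}. So $\chi_\omega$ extends, and $Z(\cS,\omega)=|\omega|^{-s/2}\zeta_L(s)$.

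We have $[\cS:\cS_f]=|\omega|$. If $\xi|_J=f$, then $B_\xi$ descends to a form on $\cS_f/(\cS_f\cap J)=\bar\cS$, whose radical has index $[\cS_f:\cS_\xi]$. This form defines a derivation from $\bar\cS$ to its dual bimodule. Since $\bar\cS$ is a separable $\mathbb F_p$-algebra, the derivation is inner. As $\xi$ runs over the extensions of $f$, the form therefore runs over the forms $B_\eta$ with $\eta$ in the dual of $\bar\cS$. Identifying this dual with $\bar\cS$ by the trace, we obtain
\[
Z^*(\cS,\omega)=|\omega|^{-s/2}\sum_{\eta\in\bar\cS}[\bar\cS:\bar\cS_\eta]^{-1-s/2}.
\]
A semisimple conjugacy class of $L$, with centralizer $L_\eta$, contributes $\gg[L:L_\eta]^{-s/2}$ to the last sum. By Green's classification \cite{Green}, each irreducible character of $L$ is attached to such a class. Boundedly many are attached to each class, and their degrees are at least $[L:L_\eta]_{p'}\gg[L:L_\eta]^{1/2}$. The lemma follows.
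\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}(3)]
Let $s>2(\sigma_n-1)$. By parts (1) and (2), $s>0$. For large $p$, apply Lemma~\ref{lem:descent} with $\cS=\cR$ and $\Omega=\widehat J$. Separating the scalar part of $\widehat\cR$, and using Lemma~\ref{lem:fields}, we get
\[
\zeta_{\GL_n(\Z/p^r)}(s)\ll p^r\int_{\sll_n(\Q_p)}H_{\Q_p}^{-1-s/2}\ll p^r .
\]
The product of $\SL_n(\Z/p^r)$ with the scalar matrices has index at most $n$ in $\GL_n(\Z/p^r)$. Each irreducible character of $\SL_n(\Z/p^r)$ has at least $p^r/(2n)$ extensions to this product. It follows that $\zeta_{\SL_n(\Z_p)}(s)$ is bounded independently of $p$, the finitely many small primes being covered by part (1).

A non-trivial irreducible representation of $\SL_n(\Z_p)$ is non-trivial on the last-column subgroup $\Z_p^{n-1}$, whose conjugates generate the group. The $\SL_{n-1}(\Z_p)$-orbit of a non-trivial character of this subgroup has at least $p^{n-1}-1$ elements. So the representation has degree at least $p^{n-1}-1$, and
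\[
\zeta_{\SL_n(\Z_p)}\Bigl(s+\frac2{n-1}\Bigr)=1+O(p^{-2}).
\]
Finally, $\zeta_{\SL_n(\Z)}=\zeta_{\SL_n(\C)}\prod_p\zeta_{\SL_n(\Z_p)}$, and the first factor has abscissa $2/n$ \cite[Proposition~1.3 and Theorem~5.1]{LL}.
\end{proof}

\section{Matrices of bounded norm}\label{sec:bounded}

\subsection{Summary of the section}
For $S\ge4$ and $T\in\mathbb R$ put
\[
\mathcal E(S,T)=\{x\in\g:\|x\|\le e^S,\ H(x)\le e^T\}.
\]

\begin{theo}\label{thm:bounded}
For every $S\ge4$ there is $n_0(S)$ such that, for all $n\ge n_0(S)$ and all $T$,
\[
\vol\mathcal E(S,T)\le S^{Cn^2}e^{9T/8}.
\]
\end{theo}

The proof rests on two propositions. For $0<\eps\le1/4$ and a matrix $Y$ with eigenvalues $\tau_1,\dots,\tau_n$, put
\[
\Psi_\eps(Y)=|\Delta(\tau)|^{-(1+\eps)/2}\prod_i|\tau_i|^{-1/3}e^{-|\tau_i|}.
\]

\begin{propo}\label{prop:kernel}
Let $n\ge8$ and $0<\eps\le1/4$. For every measurable function $\phi\ge0$ on $\g$,
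\[
\iint\phi(yz)\,\phi(zy)\,\Phi(y)\Phi(z)\,dy\,dz\le\eps^{-Cn^2}\int_\g\phi(Y)^2\,\Psi_\eps(Y)\,dY .
\]
\end{propo}

\begin{propo}\label{prop:restriction}
Let $n\ge S\ge4$ and $T\ge0$. Let $f$ be the indicator function of a measurable set $\cC\subseteq\mathcal E(S,T)$. For every $\tau\in\mathfrak t$,
\[
\int_\sK\int_\nn\bigl|\hat f\bigl(k(\tau+\nu)k^{-1}\bigr)\bigr|^2\,d\nu\,dk\le S^{Cn^2}e^{T/2}\vol\cC .
\]
\end{propo}

These are proved in \S\ref{sub:kernel} and \S\ref{sub:restriction}. The theorem is deduced in \S\ref{sub:decouple}.

\subsection{An operator on conjugacy classes}\label{sub:kernel}
Let $\tau\in\sT$ have distinct entries, and choose $\theta\in\sT$ with $\theta^2=\tau$. Define a symmetric kernel on $\sG$ by
\[
\cK(g,g')=\bigl(D(g\theta g'^{-1})\,D(g'\theta g^{-1})\bigr)^{1-n}.
\]
Write $\|\cK\|$ for its operator norm on $L^2(\sG)$. Put $m=\lfloor n/2\rfloor$ and
\[
\vartheta_j=\log|\theta_1\cdots\theta_j|,\qquad
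\Theta=\sum_{1\le j\le m}\vartheta_j+\sum_{m<j<n}(\vartheta_n-\vartheta_j).
\]

\begin{lem}\label{lem:norm}
If $n\ge8$ and $0<\eps\le1/4$, then $\|\cK\|\le\eps^{-Cn^2}(1+2|\vartheta_n|)\,e^{-2(1+\eps)\Theta}$.
\end{lem}

We estimate integrals over long chains by deforming the kernel. Theorem~\ref{thm:OT} is used here much as in the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}. For its combination with averaging over a compact group, compare \cite{DWZZ}.

\begin{proof}
\emph{1. A family of kernels.} For $0\le j\le n$ define operators on $\wedge^j\C^n$ by
\[
\Pi_j(t)=t^{-j(j-1)/2}\wedge^j\diag(1,t,\dots,t^{n-1}),\qquad
\Pi_j'(t)=t^{-j(j-1)/2}\wedge^j\diag(t^{n-1},\dots,t,1).
\]
They are polynomial in $t$. At $t=0$ they are the orthogonal projections onto the lines of $e_1\wedge\dots\wedge e_j$ and of $e_{n-j+1}\wedge\dots\wedge e_n$, respectively. Put
\begin{align*}
A_t(g,g')&=\sum_{j=0}^n\bigl\|{\wedge^j}(g\theta)\,\Pi_j(t)\,{\wedge^j}(g'^{-1})\bigr\|_2^2,\\
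A_t'(g,g')&=\sum_{j=0}^n\bigl\|{\wedge^j}(g'\theta)\,\Pi_j'(t)\,{\wedge^j}(g^{-1})\bigr\|_2^2,
\end{align*}
and $\cK_t=(A_tA_t')^{1-n}$. Then $\cK_1=\cK$, and $-\log\cK_t(g,g')$ is a continuous plurisubharmonic function of $(g,g',t)$.

Fix $B>1$ and let $\cB=\{g\in\sG:\|g\|<B,\ \|g^{-1}\|<B\}$. This is a bounded, connected, pseudoconvex domain in $\g$. Set
\[
I_N(t)=\int_{\cB^{N+1}}\prod_{i=0}^{N-1}\cK_t(g_i,g_{i+1})\,dg_0\cdots dg_N .
\]

\emph{2. Comparison with $t=0$.} Apply Theorem~\ref{thm:OT} to the constant function $1$, on the domain $\cB^{N+1}\times\{|t|<1\}$, with the weight
\[
\psi=-\sum_i\log\cK_t(g_i,g_{i+1})+2n\sum_i\log|\det g_i| .
\]
The domain and the weight are invariant under left multiplication by $\sK^{N+1}$. They are also invariant under the circle action
\[
\bigl((g_i)_i,t\bigr)\longmapsto\bigl((g_id_\lambda^{\,i})_i,\lambda t\bigr),\qquad d_\lambda=\diag(1,\lambda,\dots,\lambda^{n-1}),\quad|\lambda|=1 .
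\]
Averaging the extension over these compact groups does not increase its norm. A left $\sK$-invariant holomorphic function on $\cB$ is constant. So the first average is a function of $t$ alone, equal to $1$ at $t=0$, and the second average is the constant $1$. Hence
\[
\int_{|t|<1}I_N(t)\,d^2t\le C\,I_N(0).
\]
For $t$ in a neighbourhood of $1$ that does not depend on $N$, we have $\cK_t\ge\cK/2$ on $\cB\times\cB$. Thus $I_N(1)\le c\,2^NI_N(0)$, with $c$ independent of $N$.

The restriction $\cK_\cB$ of $\cK$ to $\cB\times\cB$ defines a compact self-adjoint operator with positive kernel. It has a non-negative unit eigenfunction $\varphi$ with eigenvalue $\|\cK_\cB\|$. For even $N$ this gives $I_N(1)\ge\|\cK_\cB\|^N\langle1,\varphi\rangle^2$. Therefore
\begin{equation}\label{eq:chain}
\|\cK_\cB\|\le2\limsup_{N\to\infty}I_N(0)^{1/N}.
\end{equation}

\emph{3. The kernel at $t=0$.} Write $g=kua$ and $g'=k'u'a'$ as in \eqref{eq:iwasawa}, and put $v_j=\sum_{i\le j}\log(a_i/a_i')$. By Jacobi's identity for complementary minors, the wedge product of the first $j$ rows of $u'^{-1}$ has norm $e^{\delta_j(u')}$. It follows that
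\[
A_0=\sum_{j=0}^ne^{2X_j},\qquad A_0'=\sum_{j=0}^ne^{2X_j'},
\]
where
\[
X_j=\vartheta_j+v_j+\delta_j(u'),\qquad X_j'=\vartheta_n-\vartheta_j+v_j-v_n+\delta_j(u').
\]
Here $X_j'$ comes from the exterior power of degree $n-j$. Note that $X_0=X_n'=0$. So $A_0\ge e^{2X_j^+}$ and $A_0'\ge e^{2X_j'^+}$ for every $j$, where $X^+=\max(X,0)$.

Put $Z_j=X_j$ for $1\le j\le m$, and $Z_j=X_j'$ for $m<j<n$. Each of these ranges has at most $m$ elements, and $m(1+2\eps)+1\le n-1$. Also $(1+2\eps)Z^+\ge(1+\eps)Z+\eps|Z|$ for all real $Z$. Hence
\[
\cK_0(g,g')\le\exp\Bigl(-2(1+\eps)\sum_{j=1}^{n-1}Z_j-2\eps\sum_{j=1}^{n-1}|Z_j|-2(\vartheta_n+v_n)^+-2(\vartheta_n-v_n)^+\Bigr).
\]
Now $\sum Z_j=\Theta+\sum\delta_j(u')+\ell(g)-\ell(g')$, where $\ell(g)$ is a fixed linear combination of the $\log a_i$. So
\[
\cK_0(g,g')\le e^{2(1+\eps)(\ell(g')-\ell(g))}\,\mathcal L(g,g'),
\]
with
\[
\mathcal L(g,g')=e^{-2(1+\eps)\Theta}\,w(u')^{1+\eps}\,e^{-2\eps\sum|Z_j|}\,e^{-2(\vartheta_n+v_n)^+-2(\vartheta_n-v_n)^+}.
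\]
For fixed $g$ and $u'$, the map from $(\log a_i')_i$ to $(Z_1,\dots,Z_{n-1},v_n)$ is affine and preserves volume. By \eqref{eq:iwasawa} and \eqref{eq:GK}, for every $g$,
\[
\int_\sG\mathcal L(g,g')\,dg'\le\beta:=c_n'\,\eps^{1-n}(e/\eps)^{n^2}(1+2|\vartheta_n|)\,e^{-2(1+\eps)\Theta}.
\]
In the product defining $I_N(0)$ the terms involving $\ell$ telescope, and $\ell$ is bounded on $\cB$. Integrating over $g_N,\dots,g_1$ in turn gives $I_N(0)\le c'\beta^N$, with $c'$ independent of $N$. By \eqref{eq:chain}, $\|\cK_\cB\|\le2\beta$. The lemma follows on letting $B\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
Let $\tau_1,\dots,\tau_n$ be the eigenvalues of $Y=yz$. We have $D(y)\le e^{\|y\|_2^2}$ and $2\sum|\tau_i|\le\|y\|_2^2+\|z\|_2^2$. So
\[
\Phi(y)\Phi(z)\le\bigl(D(y)D(z)\bigr)^{1-n}e^{-2\sum|\tau_i|}.
\]
Change variables from $z$ to $Y$. The Jacobian $|\det y|^{-2n}$ turns $dy$ into Haar measure on $\sG$. By Weyl's integration formula, $dY$ disintegrates into invariant measures on the regular semisimple classes $\sG/\sT$. On such a class write $Y=g\tau g^{-1}$, and substitute $y=g\theta g'^{-1}$. Then $z=g'\theta g^{-1}$ and $zy=g'\tau g'^{-1}$. With $\phi_\tau(g)=\phi(g\tau g^{-1})$, the contribution of the class is at most $e^{-2\sum|\tau_i|}$ times
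\begin{equation}\label{eq:class}
\int_{\sG/\sT}\int_\sG\phi_\tau(g)\,\phi_\tau(g')\,\cK(g,g')\,dg'\,d\dot g .
\end{equation}

We claim that \eqref{eq:class} is at most $\|\cK\|\int_{\sG/\sT}\phi_\tau^2$. Use a Borel section to write $\sG=(\sG/\sT)\times\sT$. Let $E_1,E_2,\dots$ be a F{\o}lner sequence in the abelian group $\sT$, and test $\cK$ on the functions $\phi_\tau\otimes|E_i|^{-1/2}1_{E_i}$. Since $\cK(gt,g't)=\cK(g,g')$ for $t\in\sT$, the claim follows from Fatou's lemma.

We are free to order the entries of $\tau$. The coefficients of the $\log|\theta_i|$ in $\Theta$ are $m,\dots,1,0,1,\dots,n-m-1$. Up to order, these are the numbers $\lceil l/2\rceil$ with $0\le l<n$. Let $r_0\le\dots\le r_{n-1}$ be the moduli of the eigenvalues, and order $\tau$ so that $e^{2\Theta}=\prod_lr_l^{\lceil l/2\rceil}$. We have $|\Delta(\tau)|\le2^{n^2}\prod_lr_l^{\,l}$, and $r_l^{1/2}\ge(r_{l-1}r_l)^{1/4}$ for odd $l$. Hence
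\[
e^{2\Theta}\ge2^{-n^2}|\Delta(\tau)|^{1/2}\prod_i\min(1,|\tau_i|)^{1/4}.
\]
Finally, $1+2|\vartheta_n|\le\prod_i\bigl(1+\bigl|\log|\tau_i|\bigr|\bigr)$ and $(1+\eps)/4\le5/16<1/3$. So Lemma~\ref{lem:norm} gives $\|\cK\|\,e^{-2\sum|\tau_i|}\le\eps^{-Cn^2}\Psi_\eps(\tau)$. Integrating over the classes proves the proposition.
\end{proof}

\subsection{A restriction estimate}\label{sub:restriction}

\begin{proof}[Proof of Proposition~\ref{prop:restriction}]
Put $\eps=1/S$. For $k\in\sK$ and $\xi\in\nn_-$, let
\[
\cC_{k,\xi}=\{b\in\bb:k(\xi+b)k^{-1}\in\cC\}.
\]
The trace form pairs $\nn$ perfectly with $\nn_-$, and trivially with $\bb$. By Plancherel's formula on $\nn_-$, the integral in the proposition is at most
\begin{equation}\label{eq:radon}
\int_\sK\int_{\nn_-}(\vol\cC_{k,\xi})^2\,d\xi\,dk .
\end{equation}

For $x$ with distinct eigenvalues, let $W(x)$ be the largest value of $w(u)$ over the $u\in\sU$ for which $u^{-1}xu$ is lower triangular. Such $u$ correspond to the $x$-stable flags in the big cell. So $W$ is defined and positive almost everywhere. For fixed $x$, any one $x$-stable flag gives a uniformly distributed flag stable under $k^{-1}xk$. By \eqref{eq:GK},
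\begin{equation}\label{eq:W1}
\int_\sK W(k^{-1}xk)^{\eps-1}\,dk\le\frac{\int_\sU w^{1+\eps}\,du}{\int_\sU w^2\,du}=\eps^{-n(n-1)/2}.
\end{equation}

Next consider the map
\[
\sU\times\mathfrak t\times\nn_-\longrightarrow\g,\qquad(u,\gamma,\nu)\longmapsto u(\gamma+\nu)u^{-1}=\xi+b .
\]
Its real Jacobian is $|\Delta(\gamma)|^2$. For fixed $(u,\gamma)$, the map $\nu\mapsto\xi$ is the unipotent linear map induced by $u$ on $\g/\bb$. We may therefore use $\xi$ as a coordinate in place of $\nu$. For fixed $\xi$, the resulting map $(u,\gamma)\mapsto b$ again has Jacobian $|\Delta(\gamma)|^2$. If $b\in\cC_{k,\xi}$, then $|\gamma_i|\le e^S$, and $|\Delta(\gamma)|^2\le e^{T/2}$ by Lemma~\ref{lem:triangular}. The area formula and \eqref{eq:GK} give, for almost all $(k,\xi)$,
\[
\int_{\cC_{k,\xi}}W(\xi+b)^{1+\eps}\,db\le e^{T/2}(ne^{2S})^n(e/\eps)^{n^2}\le S^{Cn^2}e^{T/2}.
\]
The last step uses $n\ge S$. By \eqref{eq:balls} we also have $(\vol\cC_{k,\xi})^\eps\le e^{3n^2}$. So H\"older's inequality yields
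\[
\int_{\cC_{k,\xi}}W(\xi+b)^{1-\eps}\,db\le S^{Cn^2}e^{T/2}.
\]
By the Cauchy--Schwarz inequality,
\[
(\vol\cC_{k,\xi})^2\le S^{Cn^2}e^{T/2}\int_{\cC_{k,\xi}}W(\xi+b)^{\eps-1}\,db .
\]
Thus \eqref{eq:radon} is at most $S^{Cn^2}e^{T/2}\int_\cC\int_\sK W(k^{-1}xk)^{\eps-1}\,dk\,dx$, and \eqref{eq:W1} completes the proof.
\end{proof}

\subsection{Separating the two sides of the commutator}\label{sub:decouple}

\begin{lem}\label{lem:decouple}
For each $S$ there is a number $N(S)$, independent of $n$, with the following property. The ball $\{\|x\|\le e^S\}$ has a partition into at most $N(S)$ measurable sets such that $H(x,x')\le e^{n^2}H(x)$ whenever $x$ and $x'$ lie in the same set.
\end{lem}
\begin{proof}
Choose a real polynomial $P$ with $|P(t)-\log(1+t)|\le1/4$ on $[0,4e^{2S}]$. For $x,x'$ in the ball, let $A$ be the operator $y\mapsto xy-yx'$. Then $n^{-2}\log H(x,x')$ is within $1/4$ of $n^{-2}\tr P(A^*A)$. The operator $y\mapsto ayb$ has trace $\tr a\cdot\tr b$. So $n^{-2}\tr P(A^*A)$ is a linear combination of products
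\[
\tfrac1n\tr\mathbf w(x,x^*)\cdot\tfrac1n\tr\mathbf w'(x',x'^*),
\]
where $\mathbf w$ and $\mathbf w'$ are words. The finite list of words, the coefficients, and a bound for these normalized traces depend only on $S$. Partition the ball according to the values of the normalized traces, finely enough that the combination changes by at most $1/2$ when $x'$ moves within one set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
On the ball we have $1\le H\le e^{3Sn^2}$, so we may assume that $0\le T\le3Sn^2$. Take $n\ge\max(8,S,N(S))$ and put $\eps=1/S$. Let $\cC$ be the intersection of $\mathcal E(S,T)$ with one of the sets of Lemma~\ref{lem:decouple}, and let $f=1_\cC$.

Two Gaussian integrations give
\[
H(x,x')^{-1}=\int\Phi(y)\,\Phi(xy-yx')\,dy=\iint\Phi(y)\Phi(z)\,e^{2in\operatorname{Re}\tr(xyz-x'zy)}\,dy\,dz .
\]
By Lemma~\ref{lem:decouple} and Proposition~\ref{prop:kernel},
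\begin{equation}\label{eq:main}
\begin{split}
e^{-T-n^2}(\vol\cC)^2&\le\iint_{\cC\times\cC}\frac{dx\,dx'}{H(x,x')}
=\iint\hat f(yz)\,\overline{\hat f(zy)}\,\Phi(y)\Phi(z)\,dy\,dz\\
&\le S^{Cn^2}\int_\g|\hat f|^2\,\Psi_\eps .
\end{split}
\end{equation}
Put $\varrho=4/(1+\eps)\in[16/5,4]$. In $\Psi_\eps^\varrho$ the discriminant appears as $|\Delta|^{-2}$, which cancels the Jacobian in \eqref{eq:schur}. The remaining factor $\prod|\tau_i|^{-\varrho/3}e^{-\varrho|\tau_i|}$ has integral at most $(Cn)^n$ over $\mathfrak t$. So Proposition~\ref{prop:restriction} gives
\[
\int_\g|\hat f|^2\,\Psi_\eps^\varrho\le S^{Cn^2}e^{T/2}\vol\cC .
\]
Since $\int|\hat f|^2=\vol\cC$, H\"older's inequality shows that
\[
\int_\g|\hat f|^2\,\Psi_\eps\le S^{Cn^2}e^{(1+\eps)T/8}\vol\cC .
\]
Insert this in \eqref{eq:main} and use $\eps T\le3n^2$. We obtain $\vol\cC\le S^{Cn^2}e^{9T/8}$. It remains to sum over the at most $N(S)\le n$ sets of the partition.
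\end{proof}

\section{The limiting exponent}\label{sec:end}

For $T>0$ put
\[
\Omega_T=\{x\in\g:\log H(x)<T,\ |\tr x|<n\},\qquad V(T)=\vol\Omega_T .
\]

\subsection{Removing large singular values}
A matrix in $\Omega_{Rn^2}$ may have a few very large singular values. We show that these cost more in $H^{9/8}$ than they gain in volume.

\begin{propo}\label{prop:volume}
For every $R\ge2$ there is $n_1(R)$ such that, for $n\ge n_1(R)$,
\[
\log V(Rn^2)\le\Bigl(\frac98R+C\sqrt R\Bigr)n^2 .
\]
\end{propo}
\begin{proof}
We take $n\ge R$, so that factors $e^{O(Rn)}$ are harmless.

\emph{1. Subtracting a scalar.} Let $x\in\Omega_{Rn^2}$. By Lemma~\ref{lem:triangular}, some eigenvalue $\gamma$ satisfies $\log D(x-\gamma)\le Rn$. Then $\|x-\gamma\|\le e^{Rn/2}$, and taking traces gives $|\gamma|\le1+e^{Rn/2}$. If $\gamma_0$ is a Gaussian integer nearest to $\gamma$, then $\sum_j\log^+s_j(x-\gamma_0)\le Rn$. There are $e^{O(Rn)}$ choices for $\gamma_0$, and $H$ is unchanged by adding scalars. So it suffices to bound the volume of
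\[
\Omega'=\Bigl\{x:\log H(x)\le Rn^2,\ \sum_j\log^+s_j(x)\le Rn\Bigr\}.
\]

\emph{2. Choosing a cut-off.} Let $x\in\Omega'$ and write $s_j=s_j(x)$. For $1\le i\le\lceil\sqrt R\,\rceil$ put $S_i=9R\cdot2^i$, and let $k_i$ be the number of $j$ with $s_j>e^{S_i}$. Then $k_i\le n/18$ for every $i$, and $\sum_ik_iS_i\le2Rn$. So for some $i$, the numbers $S=S_i$ and $k=k_i$ satisfy
\begin{equation}\label{eq:cutoff}
k\le n/18,\qquad kS\le2\sqrt R\,n,\qquad\log(S+2)=O(\sqrt R).
\end{equation}
For $j\le k$ put $\lambda_j=\lceil\log s_j-S\rceil$, and let $\Lambda=\sum\lambda_j\le Rn$. There are $e^{O(Rn)}$ possibilities for the data $(i,k,\lambda_1,\dots,\lambda_k)$. We fix one of them.

\emph{3. Approximating the large part.} By the singular value decomposition, $x=x_0+x_1$, where $\|x_0\|\le e^S$ and $x_1=\sum_{j\le k}s_ju_jv_j^*$ for orthonormal systems $(u_j)$ and $(v_j)$. Put $\Sigma=\diag(e^{\lambda_1},\dots,e^{\lambda_k})$. Then $x_1=e^SP\Sigma Q^*$ for some $n\times k$ matrices $P,Q$ of norm at most $1$.

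The convex body $\{P:\|P\Sigma\|\le1\}$ lies in the unit ball and has relative volume $e^{-2n\Lambda}$. A maximal packing therefore gives a subset of the unit ball, of size at most $3^{2nk}e^{2n\Lambda}$, that contains for each $P$ a point $P'$ with $\|(P-P')\Sigma\|\le1$. Approximate $Q$ by $Q'$ in the same way, and put $c=e^SP'\Sigma Q'^*$. Then
\[
x=c+y,\qquad\operatorname{rank}c\le k,\qquad\|y\|\le3e^S,
\]
and $c$ ranges over a set of at most $3^{4nk}e^{4n\Lambda}$ matrices.

\emph{4. The value of $H(y)$.} Choose $n-2k$ orthonormal vectors $e$ that are orthogonal to all the $u_j$ and $v_j$. The matrices $v_je^*$ and $eu_j^*$ form an orthonormal system. The map $\ad x_1$ sends them to the orthogonal matrices $s_ju_je^*$ and $-s_jev_j^*$. So the first $2k(n-2k)$ singular values of $\ad x_1$ dominate the numbers $s_j$, each repeated $2(n-2k)$ times. Now $\|\ad x_0\|\le2e^S$, and
\[
1+\bigl((s_j-2e^S)^+\bigr)^2\ge\tfrac19(s_je^{-S})^2\ge\tfrac19e^{2\lambda_j-2}.
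\]
It follows that
\[
\sum_{l\le2kn}\log\bigl(1+s_l(\ad x)^2\bigr)\ge4(n-2k)\Lambda-Ckn .
\]
Since $\ad c$ has rank at most $2kn$, we have $s_{l+2kn}(\ad y)\le s_l(\ad x)$ for all $l$. Use this for $l>2kn$, and bound the first $4kn$ singular values of $\ad y$ by $6e^S$. With \eqref{eq:cutoff} this gives
\[
\log H(y)\le T':=Rn^2-\tfrac{32}9n\Lambda+C\sqrt R\,n^2 .
\]

Thus $y\in\mathcal E(S+2,T')$. Only finitely many values of $S$ occur for a given $R$, so Theorem~\ref{thm:bounded} applies to all of them once $n$ is large. The part of $\Omega'$ with the given data then has volume at most
\[
3^{4nk}e^{4n\Lambda}(S+2)^{Cn^2}e^{9T'/8}\le\exp\Bigl(\frac98Rn^2+C\sqrt R\,n^2\Bigr),
\]
because the terms in $\Lambda$ cancel.
\end{proof}

\subsection{Concavity}

\begin{lem}\label{lem:concave}
The function $\log V(T)$ is concave on $(0,\infty)$.
\end{lem}
\begin{proof}
The function $H$ is a sum of squared moduli of homogeneous polynomials. So $\log H$ is plurisubharmonic, and each $\Omega_T$ is balanced. Each $\Omega_T$ is also bounded, since $\ad x$ and $\tr x$ determine $x$. The domain
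\[
\{(x,t)\in\g\times\C:\log H(x)<\operatorname{Re}t,\ |\tr x|<n\}
\]
is pseudoconvex. By Theorem~\ref{thm:B} and the remark after it, $-\log V(\operatorname{Re}t)$ is subharmonic in $t$. As it depends only on $\operatorname{Re}t$, it is convex.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Parts (1) and (2) of Theorem~\ref{thm:reduction} give $\sigma_n\ge9/8$ for every $n\ge2$.

For the upper bound, fix $R>2$ and let $n\ge n_1(R)$. The set $\Omega_{2n^2}$ contains the open unit ball, so $\log V(2n^2)\ge-Cn^2$ by \eqref{eq:balls}. By Proposition~\ref{prop:volume}, the chord of $\log V$ between $2n^2$ and $Rn^2$ has slope at most
\[
\sigma(R)=\frac{\frac98R+C\sqrt R}{R-2}.
\]
By Lemma~\ref{lem:concave}, $V(T)\le V(Rn^2)\,e^{\sigma(R)(T-Rn^2)}$ for all $T\ge Rn^2$. Hence $H^{-\sigma}$ is integrable over $\{|\tr x|<n\}$ for every $\sigma>\sigma(R)$. That integral is a constant multiple of the one in \eqref{eq:sigma}, so $\sigma_n\le\sigma(R)$. Therefore $\limsup_n\sigma_n\le\sigma(R)$, and $\sigma(R)\to9/8$ as $R\to\infty$.
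\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:global}]
Put $\eps_n=2\sigma_n-9/4$. This depends only on $n$, and tends to $0$ by Theorem~\ref{thm:complex}. Theorem~\ref{thm:local} is now parts (1) and (2) of Theorem~\ref{thm:reduction}.

The group $\SL_n(\Z)$ is dense in $\SL_n(\Z_p)$, so $\alpha(\SL_n(\Z))\ge\alpha(\SL_n(\Z_p))$. With Theorem~\ref{thm:reduction}(3) we obtain, for $n\ge3$,
\[
\frac14\le\alpha(\SL_n(\Z))\le\frac14+\eps_n+\frac2{n-1}.
\]
Finally, $\alpha(\SL_n(\Z))=\alpha_{\mathsf A_{n-1}}$ for $n\ge3$, by \cite[Theorem~1.1]{AKOV16} and the congruence subgroup property.
\end{proof}

\end{document}
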